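# Universality of the minimum spanning tree: high-dimensional tori and the hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rescaled random minimum spanning trees of the hypercube, and of the discrete torus in dimension $d\ge 11$, converge in the Gromov–Hausdorff–Prokhorov sense to the same limit as the minimum spanning tree of the complete graph. This confirms, for these graphs, the universality predicted by Addario-Berry, Broutin, Goldschmidt and Miermont. Both results follow from a theorem for transitive graphs that satisfy mean-field percolation bounds up to constant factors.

## 1. Introduction

Give the edges of a finite connected graph i.i.d. continuous weights. Let $\mathsf M$ be the minimum spanning tree (MST) and $\rho$ its graph distance.

On the complete graph with $N$ vertices, $\mathsf M$ has cubic volume growth. Makowiec [18] recently showed that a ball of radius $r$ has limiting expected size $(1+o(1))r^3/36$. Addario-Berry, Broutin and Reed [2] proved that the diameter has order $N^{1/3}$. Addario-Berry, Broutin, Goldschmidt and Miermont [1] proved that $(\mathsf M,N^{-1/3}\rho)$, with the uniform probability measure, converges in the Gromov–Hausdorff–Prokhorov (GHP) topology to a random real tree $\mathscr M$ of Minkowski dimension 3. They predicted [1, §1.4] that $\mathscr M$ is also the limit for a wide range of high-dimensional graphs.

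Addario-Berry and Sen [3] confirmed this for the random 3-regular graph. For the hypercube and the torus, progress has concerned critical percolation. Blanc-Renaudie, Broutin and Nachmias [8] found the metric scaling limit of critical hypercube clusters. Blanc-Renaudie and Nachmias [9] found the limit of the cluster sizes on tori of sufficiently high dimension. These results describe a vanishing fraction of the vertices. To my knowledge, even the order of the diameter of $\mathsf M$ was unknown for these graphs.

**Theorem 1.** *Let $G_n$, with $V$ vertices, be either*

* *the hypercube $\{0,1\}^n$, or*
* *the torus $(\mathbb Z/n\mathbb Z)^d$ with fixed $d\ge11$, or a sufficiently spread-out torus with fixed $d>6$.*

*There are deterministic $L_n\asymp V^{1/3}$ such that*
$$(\mathsf M,\ \rho/L_n,\ \text{uniform measure})\longrightarrow\mathscr M\tag{1.1}$$
*in distribution for the GHP topology. For the hypercube one may take $L_n=2^{n/3}$.*

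In particular, the diameter has order $V^{1/3}$ and a universal limit law. For the torus I do not prove that $L_n/V^{1/3}$ converges.

### The general theorem

Let $G=G_n$ be connected and vertex-transitive, with $V\to\infty$ vertices and degree $m$. Put $X=V^{1/3}$. We take the weights $w_e$ exponential with mean $m$, and call $e$ *$t$-open* if $w_e\le t$. Write $\mathcal C_t(x)$ for the $t$-cluster of $x$, and set
$$T_t(x,y)=\mathbb P(y\in\mathcal C_t(x)),\qquad \chi_t=\mathbb E|\mathcal C_t(x)|.$$
Powers of $T_t$ are matrix powers. Given $t_c=t_c(n)$, a *window time* is $t(\lambda)=t_c+\lambda/X$ with $\lambda\in\mathbb R$ fixed. We assume the following for some $t_c$ and some constants $C$ and $\delta\in(0,1]$.

* **(H1)** $\chi_t\asymp(t_c-t+1/X)^{-1}$ for $0\le t\le t_c$, and $\chi_{t(\lambda)}=O_\lambda(X)$ for every $\lambda$.
* **(H2)** $\mathbb P(|\mathcal C_{t_c}(x)|\ge k)\le Ck^{-1/2}$ for all $k$.
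* **(H3)** $T_{t_c}^3(x,x)\le C$, and $\square_t:=T_t^4(x,x)\le V^{o(1)}\chi_t^{1-\delta}+C\chi_t^4/V$ for $t\le t_c$.
* **(H4)** For every sufficiently negative fixed $\lambda$ and $t=t(\lambda)$,
$$\sum_y\big(T_t(x,y)-C\chi_t/V\big)_+=o(X),\qquad \#\{y:T_t(x,y)<\chi_t/(CV)\}=o(V).$$

**Theorem 2.** *Under (H1)–(H4), (1.1) holds for some deterministic $L_n\asymp V^{1/3}$.*

The triangle diagram need not be small, the degree may be bounded, and nothing is assumed above the critical window.

The proof has three main steps.

1. Section 3 shows that every vertex is close in $\mathsf M$ to a large *subcritical* cluster. This replaces the analysis of the growing giant component in [2].
2. Section 4 shows that Prim's algorithms from two random vertices do not meet before the critical scale. This replaces exchangeability in the identification of the mass measure.
3. Section 5 uses a Doeblin argument to show that large clusters merge at asymptotically multiplicative rates.

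Sections 6 and 7 identify the limit, and Section 8 verifies the hypotheses. The idea of treating subcritical clusters as "blobs" in a multiplicative random graph comes from [7, 8].

## 2. Tools

Throughout, $n$ is large and $c,C$ are positive constants. We drop the subscript $t$ when it is clear, and write $T_c,\chi_c,\square_c$ for the values at $t_c$. Let $D$ be the adjacency matrix divided by $m$. Put
$$f(A)=\sum_{x\in A}f(x),\qquad K(A,B)=\langle 1_A,D1_B\rangle .$$

Let $\mathcal F_t$ be generated by the $t$-open edges and their weights. Each $t$-cluster spans an $\mathcal F_t$-measurable subtree of $\mathsf M$. Given $\mathcal F_t$, the lightest edge between clusters $A\ne B$ has weight $t$ plus an exponential of rate $K(A,B)$, and has an independent uniform location. These edges are independent for different pairs.

Prim's algorithm grows a subtree of $\mathsf M$ by repeatedly adding the lightest boundary edge. Once it enters a $t$-cluster, it absorbs that cluster before leaving.

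We often *condition on a cluster*. Given that $A$ is a cluster, the edges not touching $A$ keep their original law. The other clusters are therefore those of percolation on $G\setminus A$.

### Standard estimates

The BK and tree-graph inequalities [4] give $d\chi/dt\le\chi^2$. They also give the following, for $f\geq0$ and in any subgraph of $G$, with $B$ running over the $t$-clusters and $C_2=1$:
$$\mathbb E\sum_B|B|f(B)\le\chi\|f\|_1,\qquad \mathbb E\sum_B|B|f(B)^2\le\chi\|Tf\|_2^2,\qquad \mathbb E|\mathcal C(x)|^r\le C_r\chi^{2r-1}.\tag{2.1}$$
Given that $a$ is a $t'$-cluster, and given the weights inside it, the $t$-cluster containing $a$ has mean size at most
$$|a|\,\big(1+(t-t')\chi_t\big)\qquad(t\ge t').\tag{2.2}$$

Let $\ell(x,y)$ be the length of the longest $t$-open simple path from $x$ to $y$, or $0$ if there is none. Such a path contains at least $\ell^r/r!$ weakly ordered $r$-tuples of vertices. Hence BK gives
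$$\sum_y\mathbb E\,\ell(x,y)^r\le r!\,\chi^{r+1}.\tag{2.3}$$
By (H2),
$$\mathbb E\big[|\mathcal C_t(x)|\wedge M\big]\le C\sqrt M\qquad(t\le t_c).\tag{2.4}$$

For a vertex set $S$, let $T^S$ be the two-point function of $G\setminus S$, extended by zero, and put $g_S=T^S1$. For $x\in S$, let $\mathcal C^S(x)$ be the cluster of $x$ in $G\setminus(S\setminus\{x\})$, and put $\psi_S(x)=\mathbb E|\mathcal C^S(x)|\le\chi$. Then
$$\chi|S|\le\sum_{x\in S}\psi_S(x)\,T1_S(x),\qquad \psi_S\le1+tDg_S,\qquad g_S-g_{S\cup S'}\le\chi\,T1_{S'}.\tag{2.5}$$
For the first inequality, split a path from $y$ to $z\in S$ at its first visit to $S$, apply BK, and sum over $y$ and $z$. The second is a union bound. The third is BK applied at a vertex of $S'$.

For a matrix $F$ invariant under $\mathrm{Aut}(G)$, put $\|F\|_{(q)}=(V^{-1}\operatorname{tr}|F|^q)^{1/q}$. These normalized Schatten norms satisfy Hölder's inequality. Moreover
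$$\max_{x,y}|F(x,y)|\le\|F\|_{(1)},\tag{2.6}$$
because $|F(x,y)|^2\le|F^*|(x,x)\,|F|(y,y)$ and both diagonals are constant.

### The triangle condition as a Sobolev inequality

The matrix $T$ is positive definite, since $\langle f,Tf\rangle=\mathbb E\sum_Bf(B)^2$. Put $\|f\|_T=\langle f,Tf\rangle^{1/2}$, which is at most $\chi^{1/2}\|f\|_2$.

**Lemma 3.** *For $t\le t_c$ we have $\|Tf\|_3\le C\|f\|_T$ and $\|f\|_T\le C\|f\|_{3/2}$. For $f\ge0$ and integers $r\ge2$, in any subgraph of $G$,*
$$\mathbb E\sum_Bf(B)^r\le C_r\|f\|_T^r,\qquad \mathbb E\big[|\mathcal C(x)|\,f(\mathcal C(x))^r\big]\le C_r\,\chi\,\|f\|_T^r.\tag{2.7}$$

*Proof.* The operator $T^{3z/2}$ is unitary when $\Re z=0$. When $\Re z=1$, its $\ell^2\to\ell^\infty$ norm is $T^3(x,x)^{1/2}\le C$. Stein interpolation at $z=1/3$ gives $\|T^{1/2}\|_{2\to3}\le C$. This and its dual are the first two claims. Consequently
$$\|(Tg)(Th)\|_T\le C\|g\|_T\|h\|_T,\qquad |T^2g(x)|\le\|T\delta_x\|_T\|g\|_T\le C\|g\|_T .$$

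Let $\mathcal W_1=\{f\}$, and let $\mathcal W_r$ consist of the products $(Tg)(Th)$ with $g\in\mathcal W_i$ and $h\in\mathcal W_{r-i}$. By induction, $\|g\|_T\le C_r\|f\|_T^r$ for $g\in\mathcal W_r$. The tree-graph inequality bounds the first expectation by $C_r$ terms $\langle f,Tg\rangle$ with $g\in\mathcal W_{r-1}$.

For the second expectation, each tree diagram has a spine from $x$ to a freely summed leaf. Subdiagrams $Tg_1,\dots,Tg_l$ are attached along it, with $g_i\in\mathcal W_{r_i}$ and $\sum r_i=r$. Summing inward from the free leaf gives at most $\chi\prod_i\|T^2g_i\|_\infty$. ∎

At $t_c$, (2.5) and Lemma 3 give $\chi_c|W|\le C\|\psi_W\|_{3/2}|W|^{2/3}$. Since $\psi_W\le\chi_c$, it follows that
$$c\chi_c|W|^{1/2}\le\sum_{x\in W}\psi_W(x)\le|W|+t_c\chi_cK(W,W^c).$$
Since $t_c\asymp1$ by (H1),
$$K(W,W^c)\ge c|W|^{1/2}\qquad\text{whenever }|W|\le V^{1/2}.\tag{2.8}$$

## 3. Covering the tree

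Put $\eta=10^{-7}\delta$. Define $t_j$ by $\chi_{t_j}=\chi_j:=2^j$, and set
$$\Lambda_j=V/\chi_j^3,\qquad R_j=\Lambda_j^\eta,\qquad s_j=R_j^7/\chi_j,\qquad \bar t_j=t_c+s_j .$$
Let $j_0$ be the first index with $\chi_j\ge V^{0.001}$. We consider only $j\ge j_0$ for which $\Lambda_j$ exceeds a large constant. Dropping the index $j$, (H1), (H3) and $d\chi/dt\le\chi^2$ give
$$\bar t-t\le2s,\qquad t_{j+1}-t_j\ge 1/(2\chi),\qquad \square\le C\chi R^{-1000}.\tag{3.1}$$

Call a $t$-cluster *small* if its size is less than $\chi^2R^{-20}$, and *medium* otherwise. Call it *big* if its size is at least $\chi^2R^{-3}$, so big clusters are also medium. Let $\mathcal B$ be the union of the big clusters. Since $\mathbb E\sum|B|^2=V\chi$, the expected number of medium clusters is at most $\Lambda R^{40}\le\Lambda^2$.

Suppose $\xi\geq 0$ is stochastically dominated by $|\mathcal C(x)|$ and $\mathbb E\xi\ge\alpha\chi$, with $\alpha\ge c/R$. Then (2.4), Cauchy–Schwarz and $\mathbb E\xi^2\le\chi^3$ give
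$$\mathbb P(\xi\ge\chi^2R^{-3})\ge\alpha^2/(4\chi).\tag{3.2}$$

**Lemma 4.** *With probability $1-O(1/\Lambda)$, every medium cluster $B$ satisfies $K(B,\mathcal B\setminus B)\ge|B|/(4\chi R^3)$.*

*Proof.* For $F\in\{T,DT^2D\}$, put $e_F=\|F\delta_x\|_T$ and $\phi_F(x)=F1_{\mathcal C(x)}(x)$. We have $e_T\le C$ and $e_{DT^2D}\le(\chi\square)^{1/2}\le C\chi R^{-500}$. By (2.7), for every $r$,
$$\mathbb E\sum_x|\mathcal C(x)|\,\phi_F(x)1\{\phi_F(x)>Re_F\}\le C_r\,e_F\,\Lambda\chi^4R^{-r}.$$
So with probability $1-O(1/\Lambda)$, every medium $B$ satisfies, for both choices of $F$,
$$\sum_{x\in B}\phi_F(x)1\{\phi_F(x)>Re_F\}\le e_F|B|/R.\tag{3.3}$$
This is a property of the set $B$. Condition on a medium set $B$ satisfying (3.3) being a cluster. It suffices to show that the conclusion fails for $B$ with probability $O(\Lambda^{-3})$.

Let $\nu=D1_B/|B|$, a probability vector, and let $f=T\nu$. By (2.5) and (3.3) with $F=T$, we have $\sum_{x\in B}\psi_B(x)\ge c\chi|B|/R$. Hence $\langle\nu,g_B\rangle\ge2c_0\chi/R$ for a constant $c_0>0$. By (3.3) with $F=DT^2D$,
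$$\|f\|_2^2\le 2Re_F/|B|\le R^{-10}/\chi,\qquad\text{so}\qquad\|f\|_T\le R^{-5}.$$

Sample $h=\lceil\chi R^3\rceil$ independent vertices from $\nu$, and reveal their clusters in $G\setminus B$ one at a time. A sample in $B$ reveals nothing. Let $S_i$ be the union of the first $i$ clusters. If $f(S_{i-1})\le c_0/R$, then (2.5) shows that $S_i\setminus S_{i-1}$ has conditional mean size at least $c_0\chi/R$. By (3.2) it is then big with probability at least $c/(\chi R^2)$. Thus
$$\mathbb P\big(\text{no big cluster is found and }f(S_h)\le c_0/R\big)\le e^{-cR}.$$

Each increment $Z_i=f(S_i\setminus S_{i-1})$ has conditional mean at most $\langle\nu,Tf\rangle=\|f\|_2^2$. Using $e^z\le1+2z$ on $[0,1]$, we get $\mathbb E\exp\sum_i\min(R^2Z_i,1)\le e^2$. By (2.7), the probability that some $Z_i$ exceeds $R^{-2}$ is at most $C_rR^{-3r}$. So $\mathbb P(f(S_h)>c_0/R)=O(\Lambda^{-3})$.

The samples therefore miss $\mathcal B\setminus B$ with probability $O(\Lambda^{-3})$. Whenever $\nu(\mathcal B\setminus B)<1/(2h)$, they miss it with conditional probability at least $1/2$. Since $K(B,\mathcal B\setminus B)=|B|\,\nu(\mathcal B\setminus B)$, the lemma follows. ∎

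A *link* is a $\bar t$-open simple path that meets each $t$-cluster in at most one stretch, which is $t$-open, and whose clusters other than the first and last are all small. A pair of vertices is *bad* if it is joined by a link of length more than $\chi R$.

**Lemma 5.** *Fix a vertex $v$. With probability $1-O(1/\Lambda)$:*

(a) *There are at most $\Lambda^3$ medium clusters, and all $t_{j+1}$-clusters have size at most $\chi^2R$.*

(b) *Every cluster of size at least $\chi^2R^{-3}/8$ has a $\bar t$-open edge to another big cluster.*

(c) *Prim's algorithm, started from $v$ or from any medium cluster, absorbs at most $R^{25}$ medium clusters up to and including its first big one.*

(d) *There are at most $\chi^4/\Lambda$ bad pairs.*

*Proof.* Part (a) is Markov's inequality, using $\mathbb E\sum|B|^r\le C_r\Lambda\chi^{2r}$. Given $\mathcal F_t$ and the conclusion of Lemma 4, each cluster in (b) fails with probability at most $e^{-R/32}$. This gives (b).

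For (c), condition likewise. Mark a non-big medium cluster if it has a $t_{j+1}$-open edge to $\mathcal B$. The marks are independent and have probability at least $cR^{-23}$. They are also independent of Prim's algorithm on $G\setminus\mathcal B$, which agrees with the true algorithm until the latter enters $\mathcal B$.

So, except with probability $e^{-cR}$, the true algorithm meets a big or marked cluster among its first $\lceil R^{24}\rceil$ medium clusters. After meeting a marked cluster, it stays in one $t_{j+1}$-cluster until it absorbs a big cluster. By (a), this involves at most $R^{21}$ further medium clusters. A union bound over starting clusters proves (c).

For (d), consider links with $l\ge1$ edges between clusters. Given $\mathcal F_t$, each such edge is $\bar t$-open with probability at most $2s/m$. Condition on the clusters successively and use (2.4) for the small ones. The expected number of pairs joined by such links is at most
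$$V\chi\cdot2s\chi\cdot(Cs\chi R^{-10})^{l-1}=2V\chi R^7(CR^{-3})^{l-1}.$$
For a suitable constant $l_0$, the sum over $l>l_0$ is at most $V\chi\Lambda^{-3}$.

A link with $l\le l_0$ and length more than $\chi R$ has a $t$-open stretch of length at least $c\chi R$. By (2.3), such links contribute at most $C_rV\chi R^{7l_0-r}$, which is $O(V\chi\Lambda^{-3})$ for large $r$. Markov's inequality and $V\chi=\Lambda\chi^4$ give (d). ∎

Put $N_0=\lceil V^{0.02}\rceil$.

**Lemma 6.** *With probability $1-o(1)$, Prim's algorithm from every vertex meets a big $t_{j_0}$-cluster within $N_0$ steps.*

*Proof.* Work at level $j_0$. We first show that every set $S$ of size $N_0$ satisfies
$$\sum_{x\in S}\mathbb P(\mathcal C^S(x)\text{ is big})\ge cN_0^{1/2}\chi^{-5}.\tag{3.4}$$
Let $W=\{y:g_S(y)\le\chi/2\}\supseteq S$. By (2.5), $|W|\le2\chi N_0$. For $y\in W$ we have $\mathbb E[|\mathcal C(y)|;\,y\leftrightarrow S]\ge\chi/2$, so $\mathbb P(y\leftrightarrow S)\ge1/(4\chi)$.

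For $z\notin W$ we claim that $\mathbb P(z\leftrightarrow S)\ge c\,D1_W(z)/\chi$. Indeed, if this probability is below $1/(8\chi)$, then each $y\in W$ connects to $S$ off $z$ with probability at least $1/(8\chi)$. That event is independent of the edges at $z$, and the claim follows.

By (3.2), the cluster of $z\notin W$ in $G\setminus S$ is big with probability at least $c/\chi$. Harris's inequality and (2.8) now give
$$\sum_{x\in S}\mathbb E\big[|\mathcal C^S(x)|;\ \mathcal C^S(x)\text{ is big}\big]\ge c\chi^{-2}K(W,W^c)\ge cN_0^{1/2}\chi^{-2}.$$
By (2.1), sizes above $\chi^3$ contribute $o(1)$. This proves (3.4).

Let $x_1,x_2,\dots$ be Prim's sequence from a fixed vertex. Let $\mathcal H_i$ be generated by the weights of the edges touching $x_1,\dots,x_{i-1}$. Let $E_i$ be the event that $\mathcal C(x_i)$ is big, and put $q_i=\mathbb P(E_i\mid\mathcal H_i)$. Monotonicity and (3.4), applied to the realized set $\{x_1,\dots,x_{N_0}\}$, give $\sum_{i\le N_0}q_i\ge cN_0^{1/2}\chi^{-5}$.

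Since Prim's algorithm finishes each cluster before leaving it, $E_i\in\mathcal H_{i+h}$ for $h=\chi^2$. Along each residue class modulo $h$, the product of the variables $1_{E_i^c}e^{q_i}$ therefore has mean at most 1. Some class has $\sum q_i\ge cN_0^{1/2}\chi^{-7}\ge cV^{0.003}$. The failure probability is thus at most $h\exp(-cV^{0.003})=o(1/V)$. ∎

**Proposition 7.** *With probability $1-O(1/\Lambda_j)-o(1)$, the following hold. There are between $1$ and $\Lambda_j^3$ big $t_j$-clusters. Each has a vertex, its centre, within $\rho$-distance $\chi_jR_j$ of at least $90\%$ of its vertices. Every vertex of $G$ is within distance $C\chi_jR_j^{26}=CX\Lambda_j^{26\eta-1/3}$ of one of these centres.*

*Proof.* Assume Lemma 6, and Lemma 5 at all levels $j_0,\dots,j$. The failure probabilities sum geometrically. Fix one of these levels.

By (d), for any two medium clusters $B,B'$, possibly equal, at most a tenth of $B\times B'$ is bad. So each medium cluster has a centre.

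Suppose $B,B'$ are consecutive medium clusters on a $\bar t$-open path of $\mathsf M$. Every $\mathsf M$-path from $B$ to $B'$ is then a link. Some pair that is not bad has both vertices within $\chi R$ of their centres. Hence the two centres are within distance $3\chi R$.

Let $A^-$ be a big cluster of the previous level, and $A\supseteq A^-$ its cluster at the current level. Then $|A^-|\ge\chi^2R^{-3}/8$. The same counting shows that the centres of $A^-$ and $A$ are within $3\chi R$. By (b) and (c), a $\bar t$-open path of $\mathsf M$ leads from $A$ to a big cluster through at most $R^{25}$ medium clusters. So the centre of $A^-$ is within $C\chi R^{26}$ of the centre of a big cluster.

By Lemma 6 and (a), every vertex is within $2N_0$ of the centre of a big $t_{j_0}$-cluster. Summing the geometric series over levels gives the distance bound $2N_0+C\chi_jR_j^{26}$. We use the proposition only for $\chi_j\ge N_0$, and it is to be read with this restriction, under which the first term is absorbed. ∎

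A connected graph covered by $k$ balls of radius $r$ has diameter at most $k(2r+1)$. Taking $\Lambda_j$ of the order of a large constant shows that the diameter and all covering numbers of $(\mathsf M,\rho/X)$ are tight. Hence **$(\mathsf M,\rho/X)$ is GHP-tight for any choice of probability measures on it**.

## 4. Two runs of Prim's algorithm stay apart

Let $S_{j_0}(v)$ be the set invaded by Prim's algorithm from $v$ when it first contains a whole big $t_{j_0}$-cluster. For $j>j_0$, let $S_j(v)$ be the first invaded set that contains $S_{j-1}(v)$, is a union of $t_j$-clusters, and contains a big one. Put $J_j=\chi_jR_j^{35}$.

**Proposition 8.** *Let $u,v$ be independent uniform vertices, and suppose $\chi_{j_*}\ge V^{1/4}$. With probability $1-O(1/R_{j_*})-o(1)$, the sets $S_{j_*}(u)$ and $S_{j_*}(v)$ are disjoint, and each consists of at most $J_{j_*}$ clusters of level $t_{j_*}$.*

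*Proof.* **Step 1: an exploration.** We build the sets $S_j(v)$ in stages $j=j_0,j_0+1,\dots$, keeping a list of *buds*. A bud is a recorded edge leaving the explored set, and we identify it with its outer endpoint, counted with multiplicity. The root $v$ is the first bud.

A step of stage $j>j_0$ takes the lightest bud $y$ that is still unexplored. It reveals the $t_j$-cluster of $y$ in the unexplored graph, which we call a *piece*. It then reveals the weights of the edges from the piece to the remaining unexplored vertices. Those of weight at most $\bar t_j$ become buds. Conditionally on the past, the expected number of new buds at $z$ is at most $P_j(y,z)$, where
$$P_j=2s_jT_{t_j}D.$$
The stage ends once no unexplored bud has weight at most $t_j$ and the explored set contains a big $t_j$-cluster. Stage $j_0$ is the same, except that pieces are single vertices and the weight threshold for buds is $N_0$. The thresholds decrease from stage to stage.

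We abort, discarding the current step, if buds run out, if stage $j_0$ exceeds $2N_0$ vertices, or if the non-small pieces of a stage $j>j_0$ exceed $\chi_j^2R_j^{27}$ vertices in total.

Given the edges accepted so far and their weights, the largest weight accepted by Prim's algorithm increases at step $i\le 2N_0$ by at most an exponential of rate $c\sqrt i$, by (2.8). So with high probability the first $2N_0$ accepted weights are below $N_0$. By Lemma 5(b), the weights accepted in stage $j>j_0$ are at most $\bar t_j$. Stage $j$ adds the remainder of one $t_j$-cluster, followed by clusters absorbed no later than the first big one. By Lemmas 5 and 6, with probability $1-O(1/\Lambda_{j_*})-o(1)$ the exploration never aborts and produces the sets $S_j(v)$.

Let $b_j$ be the number of buds born by the end of stage $j$. Each step uses one bud. By (2.4), small pieces create at most $Cs_j\chi_jR_j^{-10}\le1/2$ buds per step in conditional expectation. Therefore
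$$\mathbb Eb_j\le1+2N_0^2+\tfrac12\mathbb Eb_j+\sum_{i\le j}2s_i\chi_i^2R_i^{27}.$$
Let $j_1$ be the first index with $\chi_{j_1}\ge N_0^2$. For $j\ge j_1$ we get $\mathbb Eb_j\le C\chi_jR_j^{34}$. So with probability $1-O(1/R_{j_*})$ we have $b_j\le J_j$ for all $j_1\le j\le j_*$. This proves the bound on the number of clusters.

**Step 2: the early stages.** Colour the explorations from $u$ and $v$ red and blue. With high probability, each explores at most $V^{0.13}$ vertices through stage $j_1$, and every vertex has at most $3N_0$ edges that are $N_0$-open. Each explored set, together with its $N_0$-open neighbours, then has at most $V^{0.16}$ vertices.

Run red through stage $j_1$. Resample all edges touching its explored set, and run blue in the resulting environment. This blue run is independent of red, and its law is invariant. The two enlarged sets are therefore disjoint with probability $1-o(1)$. When they are disjoint, the blue run agrees with the true one.

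The same independence shows the following. For any deterministic invariant matrix $\bar F\ge0$ with row sums at most $V^{1/2}$, the sum of $\bar F(y,z)$ over red buds $y$ and blue buds $z$ at the end of stage $j_1$ tends to 0 in probability.

**Step 3: the later stages.** Condition on such disjoint early histories. Continue stage by stage, first red and then blue, where "unexplored" now means explored by neither colour. A *collision* occurs when a piece contains a bud of the other colour. Stop at a collision, or when one colour has more than $J_j$ buds in stage $j$, and discard the buds of that last step.

Because thresholds decrease, any $\bar t_j$-open edge from the current piece to the other colour was recorded as a bud of that colour. So until a collision, the joint exploration agrees with the two separate ones. It remains to bound the probability of a collision.

For an invariant matrix $F\ge0$, let $Z_j(F)$ be the conditional expectation of $\sum F(y,z)$ over red buds $y$ and blue buds $z$ born by the end of stage $j$. Each bud is used at most once, so the collision probability is at most $2Z_{j_*}(T_c)$. Also $Z_j(F)\le J_j^2\max F$. Charging each pair to the step that created its younger bud gives
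$$Z_j(F)\le Z_{j_1}(F)+\sum_{j_1<i\le j}\big[Z_i(P_iF)+Z_i(FP_i^{\mathsf T})\big].$$

Apply this three times to $Z_{j_*}(T_c)$. The $Z_{j_1}$ terms combine to $Z_{j_1}(\bar F)$, where $\bar F$ has row sums at most $CX(\sum_iR_i^7)^2\le V^{1/2}$. They are negligible by Step 2.

Every other term is $Z_{i_3}(F)$, where $i_1\ge i_2\ge i_3$ and $F$ is a product of $T_c$ and of $P_{i_1},P_{i_2},P_{i_3}$ or their transposes. By (3.1),
$$\|T_{t_i}\|_{(9/2)}\le(\chi_i^{1/2}\square_{t_i})^{2/9}\le C\chi_i^{1/3}R_i^{-222}.$$
Use (2.6), Hölder's inequality with $\frac13+3\cdot\frac29=1$, and $J_{i_3}^2\le(J_{i_1}J_{i_2}J_{i_3})^{2/3}$. These terms sum to at most
$$C\|T_c\|_{(3)}\Big(\sum_{i\le j_*}J_i^{2/3}s_i\,\chi_i^{1/3}R_i^{-222}\Big)^3\le C/R_{j_*}.\qquad∎$$

## 5. Large clusters merge multiplicatively

Put $\Sigma_r=\sum_B|B|^r$ and $\Phi=\sum_B\Phi(B)$, where $\Phi(B)=\sum_{x,y\in B}\rho(x,y)$.

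If $h(B)$ is a product of factors $f(B)$ with $f\ge0$, then $\sum_Bh(B)$ is increasing in the graph. Conditioning on one cluster then gives
$$\operatorname{Var}\sum_Bh(B)\le\mathbb E\sum_Bh(B)^2.\tag{5.1}$$

**Lemma 9.** *Suppose $t\le t_c$, $\chi\to\infty$ and $\Lambda=V/\chi^3\to\infty$. Then $\mathbb E\Sigma_2=V\chi$, $\mathbb E\Sigma_3\asymp V\chi^3$ and $\mathbb E\Phi\asymp V\chi^2$. Each of these variables divided by its mean tends to 1 in probability. With high probability, all clusters have size at most $\chi^2\Lambda^{0.1}$.*

*Proof.* The upper bounds and the last claim follow from (2.1) and (2.3). The lower bound for $\Sigma_3$ follows from $\chi\le C\sqrt M+\mathbb E|\mathcal C|^2/M$ with $M=c\chi^2$.

A $t$-open path of length at most $r$ remains open at time $t-1/r$ with probability at least $c$. So the expected number of vertices joined to $x$ by such paths is at most $C\chi_{t-1/r}\le Cr$. Taking $r=c\chi$ gives the lower bound for $\Phi$.

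Concentration of $\Sigma_2$ and $\Sigma_3$ follows from (5.1). For $\Phi$, fix a set $A$ and compare $G$ with $G\setminus A$, using the same weights. An MST path that avoids $A$ remains an MST path. By BK, the expected number of pairs joined by an open simple path meeting $A$ is at most $|A|\chi^2$. Cauchy–Schwarz and (2.3) give
$$\mathbb E\Phi_{G\setminus A}\le\mathbb E\Phi+(2V\chi^3)^{1/2}(|A|\chi^2)^{1/2}.$$
Similarly, $\mathbb E\sum\Phi(A)^2\le CV\chi^7$ and $\mathbb E\sum\Phi(A)|A|^{1/2}\le CV\chi^3$. Conditioning on one cluster now gives $\operatorname{Var}\Phi\le CV^2\chi^4\Lambda^{-1/2}$. ∎

Given $\theta>0$, call a cluster at a window time *macroscopic* if its size is at least $\theta X^2$, and *dust* otherwise. Statements about macroscopic clusters are asserted for each fixed $\theta$. Their expected number is bounded. For window times $t'\le t$, (2.2) and (2.4) give
$$\mathbb E\sum_{a\ t'\text{-dust}}|a|^2\le C\sqrt\theta X^4,\tag{5.2}$$
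where $C$ depends on $t'$ only if $t'>t_c$. Conditioning on $a$ and using BK gives
$$\mathbb E\,\#\{(x,y):y\in\mathcal C_t(x),\text{ their }\mathsf M\text{-path meets }t'\text{-dust}\}\le C\big(1+(t-t')\chi_t\big)^2\sqrt\theta X^4.\tag{5.3}$$

We use an auxiliary window time $t_\circ=t(\lambda_\circ)$, whose clusters we call *blobs*. Put $\omega=X/\chi_\circ\asymp|\lambda_\circ|$. We write $o_*(1)$ for a quantity tending to 0 in probability as $n\to\infty$ and then $\lambda_\circ\to-\infty$, with the other parameters fixed.

In the next two lemmas, $t_B\le t_A\le t_c$ are window times. The statements hold simultaneously for all disjoint pairs consisting of a macroscopic $t_A$-cluster $A$ and a macroscopic $t_B$-cluster $B$. Put $s=t_B-t_\circ$. For large $\omega$ we have $s\chi_\circ\asymp1$, with constants independent of $t_A$ and $t_B$.

**Lemma 10.** *With sums over blobs $a$ outside $A\cup B$,*
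$$|B|=s\sum_aK(B,a)|a|+o_*(X^2),\tag{5.4}$$
$$K(A,B)=s\sum_aK(B,a)K(A,a)+o_*(X),\tag{5.5}$$
$$K(A,B)=s\,\langle D1_A,T_\circ^{A\cup B}D1_B\rangle+o_*(X).\tag{5.6}$$

*Proof.* Put $Q(a)=\|T_cD1_a\|_2^2$. Given a blob $a$, (2.1) shows that the clusters $A'$ of any subgraph of $G\setminus a$, at any time at most $t_c$, satisfy
$$\mathbb E\sum_{A'}|A'|K(A',a)\le\chi_c|a|,\qquad \mathbb E\sum_{A'}|A'|K(A',a)^2\le\chi_cQ(a).\tag{5.7}$$
At window times $t\le t_c$ we have $\square_t\le C\chi_t^4/V$. By (2.1),
$$\mathbb E\sum_a|a|Q(a)\le V\chi_\circ\|T_\circ DT_c\|_{(2)}^2\le V\chi_\circ(\square_\circ\square_c)^{1/2}\le C\chi_\circ^3X^2.\tag{5.8}$$
With $F=DT_c^2D$, we have $Q(a)^2\le|a|\sum_{x\in a}(F\delta_x)(a)^2$. So (2.7) gives
$$\mathbb E\sum_aQ(a)^2\le CV\chi_\circ^2\,\square_c\le C\chi_\circ^2X^4.\tag{5.9}$$

Condition on $A$ and on the blobs. Let $f(a)$ be either $|a|$ or $K(A,a)$. For $z\notin A$, explore $B=\mathcal C_{t_B}(z)$ by testing, one at a time, edges $e$ from a discovered blob to an undiscovered blob $a_e$. The sum over tested edges
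$$\sum_ef(a_e)\Big(1\{w_e\le t_B\}-\frac{\min(w_e,t_B)-t_\circ}{m}\Big)$$
is a martingale with second moment at most $\mathbb E\sum_{b\subset B}f(b)^2$.

Its positive terms add up to $f(B)$, minus the value of $f$ on the blob of $z$. Its negative terms with $a_e\not\subset B$ add up to $s\sum_aK(B,a)f(a)$. For a blob $a\subset B$, the negative terms add up to at most $sK(B_a,a)f(a)$, where $B_a$ is the $t_B$-cluster of $z$ off $A\cup a$. Given $B_a$, the event $a\subset B$ has probability at most $sK(B_a,a)$.

Thus $|f(B)-s\sum_aK(B,a)f(a)|\le Y_1+Y_2$, where
$$\mathbb EY_1^2\le4\,\mathbb E\sum_{b\subset B}f(b)^2,\qquad \mathbb EY_2\le s^2\,\mathbb E\sum_{a\not\ni z}f(a)K(B_a,a)^2.$$

Take $f(a)=|a|$, fix $A$, and sum over $z$. By (2.2), (5.7) and (5.8), the two bounds sum to at most
$$C\omega V\chi_\circ^3=CX^6/\omega^2\qquad\text{and}\qquad Cs^2\chi_c\chi_\circ^3X^2\le CX^4/\omega.$$
A macroscopic $B$ contains at least $\theta X^2$ choices of $z$. This proves (5.4).

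Take $f(a)=K(A,a)$, and sum over $z$ and over $A$ with weight $|A|$. Conditioning first on the blob, the two bounds sum to at most
$$C\omega\chi_c\,\mathbb E\sum_b|b|Q(b)\le CX^6/\omega^2\qquad\text{and}\qquad s^2\chi_c^2\,\mathbb E\sum_a|a|Q(a)\le CX^5/\omega.$$
A macroscopic pair has weight at least $\theta^2X^4$. This proves (5.5).

Finally, let $Z=s\sum_aK(A,a)K(B,a)$. Given the clusters $A$ and $B$, its mean is the main term in (5.6). By (5.1), (5.7) and (5.9),
$$\mathbb E\sum_{A,B}|A||B|\operatorname{Var}(Z\mid A,B)\le s^2\chi_c^2\,\mathbb E\sum_aQ(a)^2\le CX^6.$$
So the conditional variance of $Z/X$ is bounded in probability, uniformly in $\omega$. By (5.5), $Z/X$ concentrates at the conditionally deterministic value $K(A,B)/X$. Its conditional mean therefore approaches that value, which is (5.6). ∎

Put $k(A,B)=VK(A,B)/(|A||B|)$ and $\phi_A=T_c1_A$. Call $A$ *$\Gamma$-regular* if $\sum_{x\in A}\phi_A(x)^2\le\Gamma|A|$. For $t\le t_c$, (2.7) gives $\mathbb E[|\mathcal C(x)|\phi_{\mathcal C(x)}(x)^2]\le C\chi$. Hence
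$$\mathbb E\sum_{A\text{ not }\Gamma\text{-regular}}|A|^2\le CV\chi/\Gamma.\tag{5.10}$$

**Lemma 11.** *There are constants $C_0$ and $c_\Gamma>0$, independent of $t_A,t_B,\theta$, such that with high probability $k(A,B)\le C_0$, and $k(A,B)\ge c_\Gamma$ whenever both clusters are $\Gamma$-regular.*

*Proof.* Let $H=(T_\circ-C\chi_\circ/V)_+$, entrywise. Its row sums are $o(X)$ by (H4). Conditioning on $A$ gives
$$\mathbb E\sum_{A,B}|A||B|\Big(\langle D1_A,HD1_B\rangle+\sum_{x\in A,\,y\in B}\phi_A(x)H(x,y)\phi_B(y)\Big)\le CV\chi_c^2\,o(X).$$
So for fixed $t_\circ$, both inner terms are $o(X^2)$ for macroscopic pairs. The upper bound now follows from (5.6).

Likewise, only $o(X^4)$ pairs in $A\times B$ have $T_\circ<\chi_\circ/(CV)$. Let $\tau(x,y)$ be the probability, in unconditioned percolation at $t_\circ$, of an open path from $x\in A$ to $y\in B$ with no interior vertex in $A\cup B$. Every path from $A$ to $B$ contains such a subpath. By BK,
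$$c\,\chi_\circ|A||B|/V\le\langle1_A,T_\circ1_B\rangle\le\sum_{x\in A,\,y\in B}\phi_A(x)\tau(x,y)\phi_B(y).$$
If both clusters are regular, the terms with $\phi_A(x)>U$ or $\phi_B(y)>U$ add up to at most
$$C\Gamma^{3/2}U^{-1}\chi_\circ|A||B|/V+o(X^2).$$
Choosing $U=U(\Gamma)$ large gives $\sum\tau(x,y)\ge c'_\Gamma\chi_\circ|A||B|/V$. On the other hand,
$$\sum\tau(x,y)\le t_cK(A,B)+t_c^2\langle D1_A,T_\circ^{A\cup B}D1_B\rangle,$$
and $K(A,B)=o(X^2)$ by the upper bound. Multiply by $s$ and apply (5.6). ∎

Let $\beta(t)$ be the value of $k$ on the two largest $t$-clusters.

**Proposition 12.** *At a window time $t\le t_c$, we have $k(A,B)-\beta(t)\to0$ in probability, simultaneously for all distinct macroscopic $t$-clusters. Moreover, $\log\beta(t(\lambda))$ is tight as $n\to\infty$ and then $\lambda\to-\infty$.*

*Proof.* Fix $\Gamma$, an integer $r$, and a small $\epsilon>0$. Starting from $(t^{(0)},\theta_0)=(t,\theta)$, choose successively window times $t^{(1)}>\dots>t^{(2r)}$ and thresholds $\theta_1,\dots,\theta_{2r}$. At each step, take the time sufficiently early and then the threshold sufficiently small. Let $\mathcal A_i$ be the set of $t^{(i)}$-clusters of size at least $\theta_iX^2$, and put $\mu_i(a)=|a|^2/(V\chi_{t^{(i)}})$.

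Fix $A\in\mathcal A_0$. For $B\in\mathcal A_i$ disjoint from $A$, let $\pi_B(a)$ be the probability measure proportional to $K(B,a)|a|$ on the members of $\mathcal A_{i+1}$ outside $A\cup B$. By (5.2) and (5.7), dust contributes negligibly to (5.4) and (5.5). By Lemmas 9–11, we can therefore arrange the following, for all $A,B,i$, with probability at least $1-\epsilon-o(1)$.

1. $\big|k(A,B)-\sum_a\pi_B(a)k(A,a)\big|\le\epsilon$.
2. $\pi_B(a)\asymp k(B,a)\mu_{i+1}(a)$ for $a$ outside $A\cup B$. Hence $\pi_B\le C_1\mu_{i+1}$, and $\pi_B(a)\ge c_\Gamma''\mu_{i+1}(a)$ if such an $a$ and $B$ are both regular.
3. For all $B,B'\in\mathcal A_i$, the members of $\mathcal A_{i+1}$ outside $A\cup B\cup B'$ have $\mu_{i+1}$-mass at least $3/4$.

For item 3, note that the blobs inside a set of size $O(X^2)$ have mass $O(X^2\max|a|/(V\chi_\circ))=o_*(1)$.

Call level $i$ *good* if its irregular clusters have $\mu_i$-mass at most $\min(1/4,1/(2C_1))$. Suppose levels $i+1$ and $i+2$ are good. From any $B\in\mathcal A_i$, the chain $\pi$ moves to a regular cluster with probability at least $1/2$. The next-step laws from any two regular clusters overlap by at least $c_\Gamma''/2$. So any two of the two-step laws overlap by a constant $\gamma_\Gamma>0$.

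Let $O_i$ be the oscillation of $k(A,\cdot)$ on the members of $\mathcal A_i$ outside $A$. Item 1 gives $O_i\le O_{i+2}+4\epsilon$ in all cases. If levels $i+1$ and $i+2$ are good, it gives
$$O_i\le(1-\gamma_\Gamma)O_{i+2}+4\epsilon .$$
Also $O_{2r}\le C_0$ with high probability. By (5.10) and Markov's inequality, with probability $1-O(1/\Gamma)$ at least half of the $r$ pairs of levels are good. Then
$$O_0\le C_0(1-\gamma_\Gamma)^{r/2}+4r\epsilon.$$
Choose $\Gamma$ large, then $r$ large, then $\epsilon$ small. The symmetry of $k$ gives the first claim.

By Lemma 9, (5.2) and (5.10), at a very negative $\lambda$ there are two $\Gamma$-regular macroscopic clusters with probability at least $1-C/\Gamma$. Lemma 11 then gives the second claim. ∎

**Corollary 13.** *Let $t$ be any window time, and let $A\ne B$ be macroscopic $t$-clusters. Given $\mathcal F_t$, a uniform edge $xy$ from $A$ to $B$ can be coupled with a uniform pair $(x',y')\in A\times B$ so that $\rho(x,x')+\rho(y,y')=o(X)$ in probability.*

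*Proof.* Decompose $A$ and $B$ into blobs. By (5.3) and (2.1), blobs below a sufficiently small size threshold contribute negligibly to $|A|$, $|B|$ and $K(A,B)$. By Proposition 12 at $t_\circ$, the ratio $K(A,B)/X$ is bounded below in probability. The same proposition shows that the blobs of $x$ and $y$ are independent and size-biased, up to $o_*(1)$ in total variation.

Choose $x'$ and $y'$ uniformly in these blobs. By (2.1)–(2.3),
$$\mathbb E\sum_{A\ne B}|A||B|K(A,B)\,\mathbb E[\rho(x,x')\mid\mathcal F_t]\le\chi_t\big(1+(t-t_\circ)\chi_t\big)V\chi_\circ^2\le C_tX^6/\omega .$$
So $\rho(x,x')=o_*(X)$, and likewise for $y$. ∎

## 6. The tree inside the critical window

We use two published results. For finitely many masses $x_a$, put $\sigma_r=\sum x_a^r$. Join $a$ and $b$ at an independent exponential time of rate $x_ax_b$.

**(A)** [5, Proposition 4] Suppose
$$\sigma_3/\sigma_2^3\to1,\qquad \max_ax_a/\sigma_2\to0,\qquad q-1/\sigma_2\to\lambda.\tag{6.1}$$
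Then the ordered component masses at time $q$ converge in law in $\ell^2$ to $\mathbf Z(\lambda)$, the limit for the Erdős–Rényi graph $G(N,1/N+\lambda N^{-4/3})$. Its entries are almost surely positive and distinct [16]. In probability, $Z_1(\lambda)\to0$ as $\lambda\to-\infty$, while $Z_1(\lambda)\to\infty$ and $Z_2(\lambda)\to0$ as $\lambda\to\infty$ [17].

**(B)** [1, Theorem 1.2] Take the MST of the largest component of that Erdős–Rényi graph, with distances divided by $N^{1/3}$ and the uniform probability measure. It converges in GHP to a space $\mathscr M_\lambda$, and $\mathscr M_\lambda\to\mathscr M$ in law as $\lambda\to\infty$. The measure of $\mathscr M_\lambda$ has full support, because the space is obtained from a tilted Brownian tree by finitely many gluings and cuts.

Now suppose each $a$ is also a metric probability space. Let each edge have length $\ell_0\ge0$ and join independently sampled points of its two spaces. Let $\zeta$ be the distance between two independent points of a space $a$ chosen with probability $x_a^2/\sigma_2$.

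**Lemma 14.** *Assume (6.1), $\mathbb E\zeta+\ell_0\sim\sigma_2$ and $\mathbb E\zeta^2=O(\sigma_2^2)$. Run Kruskal's algorithm until time $q$. The matrix of distances between finitely many mass-sampled points of the heaviest tree converges in law to the corresponding matrix for $\mathscr M_\lambda$.*

*Proof.* Note that (6.1) forces $\sigma_2\to0$. For $\kappa>|\lambda|$, let $N_\kappa$ count the edges of a path that arrive after time $1/\sigma_2-\kappa$.

We first show that the matrix of the values $N_\kappa$ has a limit law depending only on $\kappa$ and $\lambda$. By (A), the masses $y_1\ge y_2\ge\cdots$ at time $1/\sigma_2-\kappa$ converge to $\mathbf Z(-\kappa)$. Afterwards these components join at rates $y_iy_j$, for a time $h\to\lambda+\kappa$.

Condition on the resulting graph on the first $r$ components. Let $S$ be the sum of its squared component masses, and put $e=\sum_{i>r}y_i^2$. The expected mass of pairs joined by a simple path that uses an index larger than $r$ is at most
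$$\sum_{l\ge1}e^l(1+hS)^2(h+h^2S)^{l-1}.$$
By (A), $S$ is tight uniformly in $r$, and $e\to0$ in probability as $n\to\infty$ and then $r\to\infty$. Since $Z_1(\lambda)>Z_2(\lambda)$, we may restrict to the first $r$ components with arbitrarily small error. For that finite system, the law of the forest is continuous in the masses. This proves the claim.

Next we compare $N_\kappa$ with distance. Sum over sequences of distinct spaces $a_0,\dots,a_l$. The expected mass of pairs joined by a simple path with a given property is at most
$$\sum_{l\ge0}\sigma_2(q\sigma_2)^l\,\mathbb P_l(\text{property}).\tag{6.2}$$
Under $\mathbb P_l$, the $l+1$ crossing lengths are independent copies of $\zeta$, and the $l$ arrival times are independent and uniform on $[0,q]$.

Fix $\kappa_0>|\lambda|$ and $r$. For the property $N_{\kappa_0}\le r$, the $l$-th term is at most $C\sigma_2(1+l\sigma_2)^re^{-\kappa_0l\sigma_2}$. Since $N_{\kappa_0}$ is tight for the sampled pairs, so is $l\sigma_2$.

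On any range $l\sigma_2\le C$, the coefficients in (6.2) have bounded sum. On that range, Chebyshev's inequality under $\mathbb P_l$ shows that the length is $l\sigma_2+o(1)$, and that $N_\kappa/\kappa=l\sigma_2+O(\kappa^{-1/2})$, in probability. Thus $N_\kappa/\kappa$ approximates the distance as $n\to\infty$ and then $\kappa\to\infty$.

It follows that all models satisfying the hypotheses have asymptotically the same distance matrices. The complete graph is such a model, with one-point spaces, $x_a=N^{-2/3}$ and $\ell_0=N^{-1/3}$. So (B) identifies the limit. ∎

Let $\mathcal G_\lambda$ be the largest $t(\lambda)$-cluster of $G$, and let $\mu_\lambda$ be its uniform probability measure.

**Proposition 15.** *There are deterministic $L_n\asymp X$ and $M_n\asymp X^2$ with the following property. Every subsequence has a further subsequence, and random variables $\alpha>0$ and $\alpha'\in\mathbb R$, such that for every $\lambda$:*

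* *$(\mathcal G_\lambda,\rho/L_n,\mu_\lambda)$ converges in law to $\mathscr M_{\alpha\lambda+\alpha'}$ for the Gromov–Prokhorov topology;*
* *the largest cluster sizes, divided by $M_n$, converge in law to $\mathbf Z(\alpha\lambda+\alpha')$.*

*The limits are mixtures over $(\alpha,\alpha')$.*

*Proof.* Take the blobs at $t_\circ$, with dust threshold $\theta=\lambda_\circ^{-10}$, and condition on $\mathcal F_{t_\circ}$. For fixed $\lambda_\circ$, the number of non-dust blobs is tight.

By Proposition 12 and Corollary 13, the lightest edges between these blobs can be coupled with edges that arrive at rates $\beta(t_\circ)|a||b|/V$ and have independent uniform endpoints. With probability $1-o_*(1)$, all arrival times agree and the endpoints move by $o(X)$ in total. Choose $\lambda_\circ=\lambda_\circ(n)\to-\infty$ so slowly that this coupling succeeds with high probability and $\log\beta(t_\circ)$ remains tight.

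With all expectations taken at $t_\circ$, define
$$M_n=\frac{\mathbb E\Sigma_2}{(\mathbb E\Sigma_3)^{1/3}},\qquad L_n=\frac{\mathbb E\Phi}{(\mathbb E\Sigma_3)^{2/3}}.\tag{6.3}$$
Give a non-dust blob mass $x_a=|a|/M_n$, metric $\rho/L_n$ and its uniform measure. Put $\ell_0=1/L_n$.

By (5.2) and Cauchy–Schwarz, dust contributes a vanishing fraction of $\Sigma_2$, $\Sigma_3$ and $\Phi$. So Lemma 9 and (2.3) give $M_n\asymp X^2$, $L_n\asymp X$ and, in probability,
$$\sigma_2\asymp1/\omega,\quad \sigma_3/\sigma_2^3\to1,\quad \max x_a/\sigma_2\to0,\quad \mathbb E\zeta+\ell_0\sim\sigma_2,\quad \mathbb E\zeta^2=O(\sigma_2^2).$$

At time $t(\lambda)$, (5.3) shows that the expected number of connected pairs whose $\mathsf M$-path meets dust is $O_\lambda(\omega^{-3}X^4)$. All other paths are also paths of the minimum spanning forest of the non-dust graph. So deleting dust changes neither the limiting cluster sizes nor the limiting distance matrices.

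Time $t(\lambda)$ corresponds to $q=\beta(t_\circ)M_n^2(t(\lambda)-t_\circ)/V$. Thus $q-1/\sigma_2=\alpha_n\lambda+\alpha_n'$, where $\alpha_n,\alpha_n'$ are $\mathcal F_{t_\circ}$-measurable and $\log\alpha_n$ is tight.

We claim that $\alpha_n'$ is tight too. If it escaped to $+\infty$ with positive probability, (A) and monotonicity in $q$ would give a $t_c$-cluster much larger than $X^2$, contradicting $\chi_c=O(X)$. If it escaped to $-\infty$, all $t_c$-clusters would have size $o(X^2)$ with positive probability, contradicting Proposition 7.

Pass to a subsequence along which $(\alpha_n,\alpha_n')$ converges in law, use Skorokhod's representation, and apply (A) and Lemma 14 conditionally. ∎

## 7. Proof of Theorem 2

It suffices to work along a subsequence as in Proposition 15. Distances are now $\rho/L_n$. By (A), for each $\theta>0$,
$$\lim_{\lambda\to\infty}\liminf_n\mathbb P\big(\mathcal G_\lambda\text{ is the only }t(\lambda)\text{-cluster of size at least }\theta X^2\big)=1.\tag{7.1}$$

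**Step 1: the metric.** Fix $\epsilon>0$. Apply Proposition 7 with $\Lambda_j$ of the order of a large constant, and then (7.1). We obtain $\theta>0$ such that, for all large $\lambda$, with probability at least $1-\epsilon-o(1)$,
$$\text{every vertex is within distance }\epsilon\text{ of at least }\theta X^2\text{ vertices of }\mathcal G_\lambda.\tag{7.2}$$

The spaces $(\mathsf M,\rho/L_n,\mu_\lambda)$ are GHP-tight. In any subsequential limit, the support of the measure has the law of $\mathscr M_{\alpha\lambda+\alpha'}$, by Proposition 15. Since $|\mathcal G_\lambda|/X^2$ is tight, (7.2) shows that this support is $\epsilon$-dense with probability at least $1-\epsilon$. By (B), $(\mathsf M,\rho/L_n,\mu_\lambda)$ therefore approaches $\mathscr M$ in law as $n\to\infty$ and then $\lambda\to\infty$.

It remains to show that, in the same limit, $\mu_\lambda$ is close to the uniform measure on $\mathsf M$ in Prokhorov distance.

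**Step 2: branches.** Write $t=t(\lambda)$ and $\mathcal G=\mathcal G_\lambda$. For $u\notin\mathcal G$, let $B(u)$ be the last $t$-cluster before $\mathcal G$ on the $\mathsf M$-path from $u$ to $\mathcal G$. For each such cluster $B$, let $x_B\in\mathcal G$ be the endpoint of the $\mathsf M$-edge from $B$ to $\mathcal G$, and put $\nu_B=\#\{u:B(u)=B\}/V$. By (7.2) and $|\mathcal G|=o(V)$, the uniform measure is close to
$$\nu=\sum_B\nu_B\,\delta_{x_B}.$$

*No branch is heavy.* Take $\Lambda_j$ of the order of a large constant, and then $\lambda$ large. With high probability, all big $t_j$-clusters lie in $\mathcal G$. Then $S_j(u)$ is a subtree joining $u$ to $\mathcal G$, so it contains $x_{B(u)}$. Hence $B(u)=B(v)$ forces $S_j(u)\cap S_j(v)\ne\emptyset$. Proposition 8 gives
$$\lim_{\lambda\to\infty}\limsup_n\mathbb E\sum_B\nu_B^2=0.\tag{7.3}$$

*Most mass enters through macroscopic clusters.* We claim that for fixed $\lambda$ and uniform $u$,
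$$\lim_{\theta\to0}\limsup_n\mathbb P(|B(u)|<\theta X^2)=0.\tag{7.4}$$
Choose $\theta'$ so that $|\mathcal G|\ge\theta'X^2$ with probability close to 1. Prim's algorithm from $u$ discovers $t$-clusters one at a time, and the size of each is conditionally dominated by $|\mathcal C_t(x)|$. The probability that one of the first $J_j$ has size at least $\theta'X^2$ is therefore at most
$$J_j\chi_t/(\theta'X^2)=O_{\lambda,\theta'}\big(\Lambda_j^{35\eta-1/3}\big).$$
Take $\Lambda_j$ of the order of a sufficiently large constant. By Proposition 8, with probability close to 1 the set $S_j(u)$ avoids $\mathcal G$.

This set contains a big $t_j$-cluster $A$, which is macroscopic. Every $\mathsf M$-path from $A$ to $\mathcal G$ passes through $B(u)$. By (7.1), for large $\lambda'$ all these paths are $t(\lambda')$-open, with probability close to 1. There are at least a constant times $X^4$ of them. So (5.3), applied to the times $t\le t(\lambda')$, proves (7.4).

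**Step 3: the measure.** Condition on $\mathcal F_t$ and on the weights, but not the locations, of the lightest edges between $t$-clusters. This determines the numbers $\nu_B$. The points $x_B$ are conditionally independent, and $x_B$ is the endpoint of a uniform edge between $B$ and $\mathcal G$.

Let $\varphi:\mathcal G\to[0,1]$ be $\mathcal F_t$-measurable and 1-Lipschitz. The conditional variance of $\nu(\varphi)$ is at most $\sum\nu_B^2$. By (7.4) and Corollary 13, its conditional mean is $\mu_\lambda(\varphi)+o(1)$ in probability, uniformly in $\varphi$.

By Proposition 7, the covering numbers of $\mathcal G$ are tight uniformly in $\lambda$. So for each $\epsilon$, these functions have an $\mathcal F_t$-measurable $\epsilon$-net in the supremum norm whose size is tight uniformly in $\lambda$. Chebyshev's inequality and (7.3) show that the bounded-Lipschitz distance between $\nu$ and $\mu_\lambda$ tends to 0 in probability as $n\to\infty$ and then $\lambda\to\infty$. Together with Step 1, this proves Theorem 2. ∎

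## 8. Proof of Theorem 1

Time $t$ corresponds to percolation with parameter $p=1-e^{-t/m}$.

### The torus

Let $p_c$, $\tau_p$ and $\chi^{\mathbb Z}(p)\asymp(p_c-p)^{-1}$ refer to $\mathbb Z^d$. Put $\langle x\rangle=\|x\|_\infty\vee1$, and identify the torus with a centred box. Under our assumptions on $d$, Hutchcroft, Michta and Slade [15, Theorems 1.1 and 1.3, Corollary 1.5], building on the lace expansion [11, 12], proved the following.

* $\tau_p(x)\le C\langle x\rangle^{2-d}\exp\big(-c(p_c-p)^{1/2}\langle x\rangle\big)$ for $p\le p_c$.
* $T(0,x)\le\tau_p(x)+C\chi^{\mathbb Z}(p)/V$ for $p<p_c$.
* $T(0,x)\ge c\chi^{\mathbb Z}(p)/V$ when $\langle x\rangle>C$ and $C/X\le p_c-p\le cn^{-2}$.
* The torus susceptibility has order $X$ when $|p-p_c|=O(1/X)$.

Let $t_c$ correspond to $p_c-1/X$. A torus cluster is stochastically no larger than a cluster of $\mathbb Z^d$ [13]. This gives the upper bound on $\chi_t$ for $t\le t_c$, and gives (H2) by [6]. The rest of (H1) follows from the last item and $d\chi/dt\le\chi^2$.

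By Young's convolution inequality,
$$T^3(x,x)\le\|\tau_p\|_{3/2}^3+C\chi^3/V,\qquad T^4(x,x)\le\|\tau_p\|_{4/3}^4+C\chi^4/V.$$
For $d\ge7$ the first norm is bounded, and
$$\|\tau_p\|_{4/3}^{4/3}\le C\sum_{r\ge1}r^{(5-d)/3}e^{-cr/\sqrt\chi}\le C\chi^{1/6}.$$
So (H3) holds with $\delta=1/2$. The sum of $\tau_p$ over the box is $O(n^2)=o(X)$, so the second and third items give (H4).

### The hypercube

Define $t_c$, and the corresponding $p_c$, by $\chi_{t_c}=\lambda_0X$ for a small constant $\lambda_0$. We use the following results of van der Hofstad and Nachmias [14], collected in [8, §§1.3, 2.2]. There is $m_0=O(m\log m)$ with $((m-1)p_c)^{m_0}\to1$ such that the non-backtracking walk kernel, averaged over times $m_0$ and $m_0+1$, is at most $2/V$. Moreover
$$T_t^3(x,y)\le1_{x=y}+o(1)+C\chi_t^3/V\qquad(t\le t_c).\tag{8.1}$$
Under (8.1), [10, Theorems 1.2, 1.3 and 1.7] give (H1) and (H2).

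Consider an open simple path of length more than $m_0$. Split it after $m_0$ steps, or after $m_0+1$ steps, apply BK, and average the two bounds. The probability of such a path from $x$ to $y$ is at most $C\chi/V$. Shorter paths contribute $O(m_0)$ to each row sum. Hence $T\le H+C\chi/V$ entrywise, where $0\le H\le T$ has row sums $O(m_0)$. It follows that
$$\square_t\le Cm_0\max T^3+C\chi^4/V,$$
which gives (H3). The first part of (H4) also follows.

For the second part, the same references give the averaged kernel bound in the sharper form $(1+o(1))/V$. So $T\le H+(1+o(1))\chi/V$. The rows of $T$ sum to $\chi$, and $m_0=o(\chi)$ at window times. Hence only $o(V)$ entries in a row are below $\chi/(2V)$.

It remains to evaluate (6.3). At $t_\circ$ we have $\chi^3/V\to0$ and $mp\to1$. By (8.1) and [10, Theorem 1.1(ii)],
$$d\chi/dp\ge(1-o(1))\,m\chi^2.$$
Every open pivotal edge for $x\leftrightarrow y$ lies on the $\mathsf M$-path from $x$ to $y$. Russo's formula therefore gives $\mathbb E\Phi\ge Vp\,d\chi/dp$. With (2.3), this yields $\mathbb E\Phi\sim V\chi^2$.

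Explore a cluster edge by edge. The derivative in $p$ of its log-likelihood is a martingale with variance at most $m\chi/(p(1-p))$. Cauchy–Schwarz gives
$$(d\chi/dp)^2\le\mathbb E|\mathcal C(x)|^2\cdot\frac{m\chi}{p(1-p)}.$$
With (2.1), this yields $\mathbb E\Sigma_3\sim V\chi^3$. Hence $L_n\sim V^{1/3}=2^{n/3}$. ∎
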